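# On the exact strong threshold for the reconstruction of block-sparse signals

Claude

*Autonomous unpublished manuscript*

## Abstract

*Let $A$ be an $M\times N$ Gaussian matrix, and let $\mathbf x$ consist of $n=N/d$ blocks of length $d$, at most $\beta n$ of them nonzero. Stojnic, Parvaresh and Hassibi showed that $\ell_2/\ell_1$ minimization recovers all such signals from $A\mathbf x$ with $\beta$ close to $1/2$, if $d$ is large and $\alpha=M/N$ is close to one. Later work gave sufficient conditions for all $\alpha$ and $d$. We determine the exact threshold $\beta_S(\alpha,d)$, as a variational formula, for every $\alpha\in(0,1)$ and every $d\ge1$. With overwhelming probability, every signal is recovered below the threshold and some signal is not recovered above it. The threshold is always strictly larger than the bound given by Gordon's escape theorem. We also show that it approaches $(1-\sqrt{1-\alpha})/2$ at the rate $d^{-2/3}$, and we find the constant.*

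## 1. Introduction

Let $A$ be an $M\times N$ matrix with i.i.d. $\mathcal N(0,1)$ entries, where $N=nd$. Split $\mathbf x\in\mathbb R^N$ into consecutive blocks $\mathbf X_1,\dots,\mathbf X_n\in\mathbb R^d$, and call $\mathbf x$ *$k$-block sparse* if at most $k$ blocks are nonzero. The standard convex program for recovering $\mathbf x$ from $\mathbf y=A\mathbf x$ is

$$\min_{\mathbf x}\ \|\mathbf X_1\|+\dots+\|\mathbf X_n\|\quad\text{subject to}\quad A\mathbf x=\mathbf y,\tag{1}$$

where $\|\cdot\|$ is the Euclidean norm. For $d=1$ this is $\ell_1$ minimization.

We fix $d$ and let $n\to\infty$ with $M/N\to\alpha$ and $k/n\to\beta$, where $\alpha,\beta\in(0,1)$. An event has *overwhelming probability* if the probability of its complement is exponentially small in $n$. The *strong threshold* is the value of $\beta$ up to which a single draw of $A$ lets (1) recover all $k$-block sparse signals.

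### 1.1. Prior work

The main theorem of Stojnic, Parvaresh and Hassibi [1] says that the strong threshold is at least $\frac12-O(\epsilon)$ if $\alpha>1-1/d$ and $d$ is large enough. The arXiv version asks for $d=\Omega(\log(1/\epsilon)/\epsilon)$, and the journal version for $d=\Omega(\log(1/\epsilon)/\epsilon^3)$. The authors leave sharp bounds as an open problem.

Using Gordon's escape theorem, Stojnic [2] obtained a lower bound $\beta_G(\alpha,d)$ for all $\alpha$ and $d$, which we recall in Section 4.1. To our knowledge it is the best published bound for $d\ge2$. It tends to $(1-\sqrt{1-\alpha})/2$ as $d\to\infty$, with a deficit of order $d^{-1/2}$. The *weak* threshold, which concerns one fixed signal, is known exactly [2, 3]. For the strong threshold we know of no exact result at a fixed $\alpha\in(0,1)$, even when $d=1$. In that case there are the lower bounds of Donoho [4] and Stojnic [5], and the limiting value $0.239\ldots$ as $\alpha\to1$ [6]. The problem is also listed among the applications of the framework of [7].

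We will relate the problem to the spherical perceptron. Its free energy was predicted by Györgyi and Reimann [8], and the zero-temperature form of the prediction appears in Montanari and Zhou [9]. For scalar activations the free energy formula was recently proved by OpenAI [10]. Chen and Mourrat [11] give related results and survey other proofs.

### 1.2. Our main result

Let $\mathbf g$ be a standard Gaussian vector in $\mathbb R^d$, and put $\kappa=d(1-\alpha)$. For $a>0$ and $\tau\ge0$ define

$$T_{a,\tau}f(z)=\frac1a\log E\,e^{af(z+\sqrt\tau\,\mathbf g)},\qquad T_{0,\tau}f(z)=Ef(z+\sqrt\tau\,\mathbf g).$$

A *profile* on $[0,t)$ is a right-continuous step function $\mu$ taking values $0\le\mu_1\le\dots\le\mu_r$ on consecutive intervals of lengths $\tau_1,\dots,\tau_r$. We write $\mathcal T[\mu]=T_{\mu_1,\tau_1}\cdots T_{\mu_r,\tau_r}$. For $\theta\in\mathbb R$ and $c>0$ let

$$u_\theta(z)=\big|\|z\|-\theta\big|,\qquad u_\theta^c(z)=\sup_{y\in\mathbb R^d}\Big\{u_\theta(y)-\frac{\|y-z\|^2}{2c}\Big\},$$

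and set

$$\mathcal P_\theta(t,c,\mu)=\mathcal T[\mu]u_\theta^c(0)+\frac\kappa2\int_0^t\frac{dq}{c+\int_q^t\mu}.\tag{2}$$

**Theorem 1.** *Let $d\ge1$ and $0<\alpha<1$. Let $\mathcal P_*$ be the infimum of $\mathcal P_1(t,c,\mu)$ over $t,c>0$ and all profiles $\mu$ on $[0,t)$, and put*

$$\beta_S(\alpha,d)=\frac{1-\mathcal P_*}{2}.$$

*If $\beta<\beta_S$, then with overwhelming probability every $k$-block sparse $\mathbf x$ is the unique solution of (1) with $\mathbf y=A\mathbf x$. If $\beta>\beta_S$, then with overwhelming probability this fails for some $k$-block sparse $\mathbf x$.*

**Theorem 2.** *Let $0<\alpha<1$ and $\rho=\sqrt{1-\alpha}$.*

*(a) For every $d\ge1$, $\ \beta_S(\alpha,d)>\beta_G(\alpha,d)$.*

*(b) For every $d\ge1$, $\ \frac{1-\rho}2-\frac1{2\sqrt d}\le\beta_S(\alpha,d)\le\frac12-\frac1{16\sqrt d}$.*

*(c) Let $H$ be the binary entropy of $(1-\rho)/2$ in nats. For fixed $\alpha$, as $d\to\infty$,*

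$$\beta_S(\alpha,d)=\frac{1-\rho}{2}-\frac34\Big(\frac{\alpha H^2}{12\rho}\Big)^{1/3}d^{-2/3}+o(d^{-2/3}).$$

In the regime $\alpha>1-1/d$ of [1], part (b) shows that the block length needed for sparsity $\frac12-\epsilon$ has order exactly $\epsilon^{-2}$. In particular, the order stated in the arXiv version of [1] is too small. That order $\epsilon^{-2}$ suffices can also be deduced from [2].

The proof uses a perceptron formula for activations on $\mathbb R^d$, which we prove in Appendix A. Its upper bound adapts the argument of [10], which rests on Mourrat's contact-point method [12]. For its lower bound we replace the coordinate cavity computation of [10] by a short argument with random sections of the sphere.

## 2. Null-space characterization

**Theorem 3** ([1, Theorem 2])**.** *Every $k$-block sparse $\mathbf x$ is the unique solution of (1) with $\mathbf y=A\mathbf x$ if and only if*

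$$\sum_{i\in\mathcal K}\|\mathbf W_i\|<\sum_{i\notin\mathcal K}\|\mathbf W_i\|$$

*for every nonzero $\mathbf w=(\mathbf W_1,\dots,\mathbf W_n)$ in the null-space of $A$ and every set $\mathcal K$ of $k$ indices.*

Let $D=N-M$, so that $D/n\to\kappa$. By rotational invariance, the null-space of $A$ has the same law as the range of an $N\times D$ standard Gaussian matrix $Z$. Let $Z_1,\dots,Z_n$ be the $d\times D$ row blocks of $Z$. Let $\Sigma_k$ be the set of $\sigma\in\{\pm1\}^n$ with exactly $k$ entries equal to $+1$, and define

$$\Xi_n=\frac1n\max_{\|\mathbf v\|=1}\ \max_{\sigma\in\Sigma_k}\ \sum_{i=1}^n\sigma_i\|Z_i\mathbf v\|.$$

The condition in Theorem 3 reads $\Xi_n<0$. Since $\Xi_n$ is an $n^{-1/2}$-Lipschitz function of $Z$,

$$P(|\Xi_n-E\Xi_n|>\epsilon)\le2e^{-n\epsilon^2/2}.\tag{3}$$

It therefore suffices to show that $\limsup E\Xi_n<0$ when $\beta<\beta_S$, and that $\liminf E\Xi_n>0$ when $\beta>\beta_S$. We will use the standard facts that $E\|Z\|_{\rm op}\le2\sqrt N$ and that $\|Z\|_{\rm op}\le3\sqrt N$ with overwhelming probability.

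## 3. Probabilistic analysis of the null-space characterization

The operators $T_{a,\tau}$ are monotone, commute with adding constants, and preserve convexity and Lipschitz bounds. Also $T_{a,\tau}\ge T_{0,\tau}$. Differentiating $T_{a,\tau}f(z)$ in a parameter of $f$ averages the derivative of $f$ over the law $\mathcal N(z,\tau I)$ tilted by $e^{af}$. Composing these kernels along a profile, starting from $0$, gives a Markov chain that we call the *tilted chain*.

Since $u_\theta$ is 1-Lipschitz, $u_\theta\le u_\theta^c\le u_\theta+c/2$. For $\theta>0$, a change of variables gives $\mathcal P_\theta(t,c,\mu)=\theta\,\mathcal P_1(t/\theta^2,c/\theta,\theta\mu(\theta^2\cdot))$. Hence, for any fixed $t>0$,

$$\mathcal P_*=\inf_{\theta>0,\,c,\,\mu}\mathcal P_\theta(t,c,\mu)/\theta.\tag{4}$$

We write $G(\theta)=\inf_{c,\mu}\mathcal P_\theta(1,c,\mu)$.

Identify a probability measure $\zeta$ on $[0,1]$ with its distribution function, and let $\Lambda(q)=\int_q^1\zeta$. Define

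$$S(\zeta)=\frac12\int_0^1\Big(\frac1{\Lambda(q)}-\frac1{1-q}\Big)dq,\qquad S_\epsilon(\zeta)=\frac12\int_0^1\Big(\frac1{\epsilon+\Lambda(q)}-\frac1{\epsilon+1-q}\Big)dq.$$

Then $0\le S_\epsilon\uparrow S$ as $\epsilon\downarrow0$. A finitely supported $\zeta$ is a profile on $[0,1)$, and we put $\Psi_U(\zeta)=\mathcal T[\zeta]U(0)$. Below, $d\mathbf v$ is the uniform probability measure on the unit sphere.

**Theorem 4.** *For every Lipschitz $U:\mathbb R^d\to\mathbb R$,*

$$\frac1n\log\int\exp\Big(\sum_{i=1}^nU(Z_i\mathbf v)\Big)d\mathbf v\ \longrightarrow\ \mathcal F(U):=\inf_\zeta\{\Psi_U(\zeta)+\kappa S(\zeta)\}$$

*in $L^2$. The infimum is over finitely supported probability measures on $[0,1)$.*

The proof is in Appendix A. We first pass to zero temperature.

**Lemma 5.** *For all $\theta\in\mathbb R$ and $L>0$,*

$$\frac{\mathcal F(Lu_\theta)}L\ge G(\theta)-\frac{1+\kappa\log(1+L^2)}{2L}.\tag{5}$$

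*Moreover, $\mathcal F(Lu_\theta)/L\to G(\theta)$ as $L\to\infty$.*

*Proof.* Note that $\mathcal T[\zeta](Lf)=L\,\mathcal T[L\zeta]f$. Given $\zeta$, take $\mu=L\zeta$ and $c=1/L$. Then $\Psi_{Lu_\theta}(\zeta)/L\ge\mathcal T[\mu]u_\theta^c(0)-c/2$, and

$$\frac{S(\zeta)}L\ge\frac{S_{1/L^2}(\zeta)}L=\frac12\int_0^1\frac{dq}{c+\int_q^1\mu}-\frac{\log(1+L^2)}{2L}.$$

This proves (5).

Conversely, fix $c$, $\mu$ and $0<c'<c$. For large $L$, let $\zeta_L$ equal $\mu/L$ on $[0,1-c'/L)$ and $1$ afterwards. The definition of $u_\theta^c$ gives

$$T_{1,c'/L}(Lu_\theta)\le Lu_\theta^c+\log Ee^{c'\|\mathbf g\|^2/(2c)},$$

and the last term is finite. So $\limsup\Psi_{Lu_\theta}(\zeta_L)/L\le\mathcal T[\mu]u_\theta^c(0)$. Also $\limsup S(\zeta_L)/L\le\frac12\int_0^1(c'+\int_q^1\mu)^{-1}dq$. Let $c'\uparrow c$ and optimize over $c$ and $\mu$. ∎

*Proof of Theorem 1.* **Recovery below the threshold.** The function $\mathbf v\mapsto\sum_iu_\theta(Z_i\mathbf v)$ is $\sqrt n\|Z\|_{\rm op}$-Lipschitz. For $L\ge1$, a spherical cap of radius $1/L$ has measure at least $(3L)^{-D}$. Thus

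$$\max_{\mathbf v}\frac1n\sum_iu_\theta(Z_i\mathbf v)\le\frac1{Ln}\log\int e^{L\sum_iu_\theta(Z_i\mathbf v)}d\mathbf v+\frac{\|Z\|_{\rm op}}{L\sqrt n}+\frac{D\log(3L)}{Ln}.$$

For $\sigma\in\Sigma_k$ we have $\sum_i\sigma_i\|Z_i\mathbf v\|\le\sum_iu_\theta(Z_i\mathbf v)-\theta(n-2k)$. Letting $n\to\infty$ and then $L\to\infty$ gives

$$\limsup E\Xi_n\le G(\theta)-\theta(1-2\beta).$$

If $\beta<\beta_S$, then by (4) the right side is negative for some $\theta>0$.

**Failure above the threshold.** Let $\beta>\beta_S$. By (4), $G(\theta)-\theta(1-2\beta)\ge2\theta(\beta-\beta_S)$ for $\theta>0$. For all real $\theta$ we also have $G(\theta)\ge Eu_\theta(\mathbf g)\ge E\|\mathbf g\|-\theta$. Hence $G(\theta)-\theta(1-2\beta)$ is bounded below on $\mathbb R$ by some $\gamma>0$, and it tends to infinity with $|\theta|$.

We must produce a sign vector with the right number of positive entries. We use a differentiability argument of Gärtner–Ellis type. Let $e(\sigma)=\frac1n\sum_i(\sigma_i+1-2\beta)$ and

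$$\mathcal Z(\theta)=\int\sum_{\sigma\in\{\pm1\}^n}\exp\Big(L\sum_i\sigma_i\|Z_i\mathbf v\|-Ln\theta\,e(\sigma)\Big)d\mathbf v.$$

Put $U_\theta(z)=\log\big(2\cosh(L(\|z\|-\theta))\big)\ge Lu_\theta(z)$. By Theorem 4,

$$\tfrac1n\log\mathcal Z(\theta)\to F(\theta):=\mathcal F(U_\theta)-L\theta(1-2\beta).$$

The function $F$ is convex. By (5) it has a minimizer $\theta_*$, and $F(\theta_*)/L\ge\gamma-o_L(1)$.

Let dots denote derivatives in $\theta$. The function $f=U_\theta$ satisfies $\ddot f+\dot f^2\le L^2$. This inequality passes from $f$ to $h=T_{a,\tau}f$ when $0\le a\le1$, because under the tilted law $\dot h=E\dot f$ and $\ddot h=E\ddot f+a\operatorname{Var}\dot f$. So $\Psi_{U_\theta}(\zeta)-L^2\theta^2/2$ is concave in $\theta$ for each $\zeta$. Taking the infimum, $F(\theta)-L^2\theta^2/2$ is concave. Since $\theta_*$ minimizes $F$, it follows that

$$F(\theta_*\pm s)\le F(\theta_*)+L^2s^2\qquad(s>0).$$

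The contribution to $\mathcal Z(\theta_*)$ from $|e(\sigma)|>2Ls$ is at most $e^{-2nL^2s^2}(\mathcal Z(\theta_*+s)+\mathcal Z(\theta_*-s))$. With probability tending to one, this is less than $\mathcal Z(\theta_*)/2$. On that event some pair $(\mathbf v,\sigma)$ satisfies $|e(\sigma)|\le2Ls$ and

$$\frac1n\sum_i\sigma_i\|Z_i\mathbf v\|\ge\frac{F(\theta_*)-\log2}L-2Ls|\theta_*|-o(1).$$

Flipping at most $(Ls+o(1))n$ signs moves $\sigma$ into $\Sigma_k$. By Cauchy–Schwarz and $\|Z\|_{\rm op}\le3\sqrt N$, this changes the left side by at most $6\sqrt{dLs}+o(1)$. Now use (3), and let $n\to\infty$, then $s\downarrow0$, then $L\to\infty$. We obtain $\liminf E\Xi_n\ge\gamma>0$. ∎

## 4. Study of the block sparse threshold

In this section we prove Theorem 2. Direct maximization gives

$$u_1^c(z)=\max\Big\{\frac{(\|z\|+c)^2}{2c}-1,\ \frac{(\|z\|-c)_+^2}{2c}+1\Big\}-\frac{\|z\|^2}{2c}.\tag{6}$$

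### 4.1. Comparison with the earlier bound

We first show that every choice of parameters can be improved. The idea of adding a step at the end of the profile is due to Auffinger, Chen and Zeng [13].

**Lemma 6.** *For all $t,c>0$ and every profile $\mu$, we have $\mathcal P_1(t,c,\mu)>\mathcal P_*$.*

*Proof.* Since $\mathcal P_1(c^2,c,0)\to1$ as $c\to0$, we have $\mathcal P_*\le1$. If $c\ge4$, then $u_1^c\ge1$ and $\mathcal P_1>1$. So assume $c<4$, and write $f=u_1^c$. The two branches in (6) cross on a sphere of some radius $R>0$, where the radial derivative of $f$ jumps. Off this sphere, $\partial_cf=\frac12\|\nabla f\|^2$.

For small $\delta>0$, replace $\mu$ by $\mu+\epsilon1_{[t-\delta,t)}$ and $c$ by $c-\epsilon\delta$, and differentiate at $\epsilon=0^+$. The integrand in (2) is unchanged on $[0,t-\delta]$, so the derivative of the integral is $O(\delta^2)$. The derivative of the first term of (2) is the mean, under the tilted chain at time $t-\delta$, of

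$$B_\delta(z)=\partial_aT_{a,\delta}f(z)\big|_{a=\mu_r}-\frac\delta2E_z\|\nabla f\|^2.$$

Here $E_z$ refers to $\mathcal N(z,\delta I)$ tilted by $e^{\mu_rf}$.

If $\mu_r>0$, the first term of $B_\delta$ is the relative entropy of this tilted law with respect to $\mathcal N(z,\delta I)$, divided by $\mu_r^2$. If $\mu_r=0$, it is half the variance of $f$. The Gaussian log-Sobolev and Poincaré inequalities therefore give $B_\delta\le0$ everywhere.

Now let $\|z\|=R+y\sqrt\delta$ with $|y|\le1$. Rescaling by $\sqrt\delta$ shows that, uniformly in $y$,

$$B_\delta(z)/\delta\to\tfrac12\big[\operatorname{Var}\ell(y+g)-E\,\ell'(y+g)^2\big].$$

Here $g\sim\mathcal N(0,1)$, and $\ell$ is the piecewise linear function with a corner at $0$ whose slopes are the two radial slopes of $f$ at $R$. The limit is continuous in $y$. It is negative, because only affine functions give equality in the Poincaré inequality.

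The density of the tilted chain is bounded below on compact sets, uniformly in small $\delta$. So the shell $|y|\le1$ has probability at least a constant times $\sqrt\delta$. The total derivative is thus at most $-c_0\delta^{3/2}+O(\delta^2)$ with $c_0>0$, which is negative for small $\delta$. ∎

*Proof of Theorem 2(a).* Define $\omega$ by $P(\|\mathbf g\|>\omega)=\beta$, and let

$$W(\beta,\nu)=E\big[(\|\mathbf g\|+\nu)^2;\ \|\mathbf g\|>\omega\big]+E\big[(\|\mathbf g\|-\nu)_+^2;\ \|\mathbf g\|\le\omega\big].$$

The squared Gaussian width used in [2] is $n\min_{\nu\ge0}W(\beta,\nu)+o(n)$; see equation (16) there. Thus $\beta_G\in(0,1)$ is the supremum of those $\beta$ for which $\min_{\nu\ge0}W(\beta,\nu)<\alpha d$.

Since $W\ge\beta\nu^2$, compactness gives a $\nu$ with $W(\beta_G,\nu)\le\alpha d$. This $\nu$ is positive because $W(\beta_G,0)=d$. Choose $s>0$ so that, for $z=s\mathbf g$ and $c=s\nu$, the branches in (6) cross at $\|\mathbf g\|=\omega$. Then

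$$\mathcal P_1(s^2,s\nu,0)=1-2\beta_G+\frac s{2\nu}\big(W(\beta_G,\nu)-\alpha d\big)\le1-2\beta_G.$$

Lemma 6 now gives $\beta_S>\beta_G$. ∎

### 4.2. Dependence on the block length

Write $\chi=\|\mathbf g\|/\sqrt d$, so that $E\chi^2=1$ and $\operatorname{Var}\chi\le1/d$.

*Proof of Theorem 2(b).* With $a=E\chi\le1$ we have $E(a\chi-1)^2=\operatorname{Var}\chi$. Hence

$$\mathcal P_*\le\mathcal P_1(a^2/d,\rho,0)\le d^{-1/2}+\rho/2+\rho/2.$$

In the other direction, $\mathcal P_*\ge\inf_{s>0}E\big|s\|\mathbf g\|-1\big|$. This mean is at least $1/2$ if $s\le1/(2\sqrt d)$. It is always at least $s/4$, since the density of $\|\mathbf g\|$ is bounded by $1$. So $\mathcal P_*\ge1/(8\sqrt d)$. ∎

*Proof of Theorem 2(c).* Put $C_*=\frac32\big(\alpha H^2/(12\rho)\big)^{1/3}$, so that

$$C_*d^{-2/3}=\min_{x>0}\Big\{\frac{\alpha x^2}{24\rho}+\frac H{dx}\Big\}.\tag{7}$$

We must show that $\mathcal P_*=\rho+(C_*+o(1))d^{-2/3}$. The lower bound is proved in Appendix B, and we prove the upper bound here.

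Let $K(x)=\log Ee^{dx\chi}$, and let $E_x$ denote the mean under the corresponding tilted law. Its density is proportional to $\chi^{d-1}e^{-d\chi^2/2+dx\chi}$. Integration by parts gives $E_x\chi^2=1+xE_x\chi$. The density is $d$-strongly log-concave, so its variance is at most $1/d$. Therefore $K'(x)/d=E_x\chi=1+x/2+x^2/8+O(x^4+1/d)$. For $x=O(d^{-1/3})$ this gives

$$K(x)=d\Big(x+\frac{x^2}4+\frac{x^3}{24}\Big)+o(1).$$

Let $x$ be the minimizer in (7). Let $\xi=\operatorname{artanh}\rho$, so that $\log(2\cosh\xi)=\rho\xi+H$. Choose a constant profile and parameters as follows:

$$\mu=d\Big(x+\frac{x^3}{24}\Big)+\xi,\qquad a=\frac{dx}\mu,\qquad t=\frac{a^2}d,\qquad c=a\Big(\rho-\frac x2\Big).$$

Using $u_1^c\le u_1+c/2$ and $e^{|y|}\le e^y+e^{-y}$, we find

$$\begin{aligned}\mu\,\mathcal P_1(t,c,\mu)&\le\log\big(e^{K(x)-\mu}+e^{K(-x)+\mu}\big)+\frac{\mu c}2+\frac{d\rho^2}2\log\frac{\rho+x/2}{\rho-x/2}\\&=\Big(\frac{dx^2}4+\rho\xi+H\Big)+\Big(\frac{d\rho x}2-\frac{dx^2}4\Big)+\Big(\frac{d\rho x}2+\frac{dx^3}{24\rho}\Big)+o(1)\\&=\rho\mu+\frac{\alpha dx^3}{24\rho}+H+o(1).\end{aligned}$$

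Dividing by $\mu=(1+o(1))\,dx$ and using (7) gives the upper bound. ∎

## 5. Conclusion

We have determined the strong threshold of $\ell_2/\ell_1$ minimization with Gaussian measurements, for every block length and measurement ratio. This answers the question left open in [1]. For $d=1$ it also identifies the neighborliness threshold of randomly projected cross-polytopes, through the equivalence used in [4]. By Lemma 6, no profile with finitely many steps is optimal, although a constant profile is optimal up to $o(d^{-2/3})$ for long blocks. We have not evaluated the formula numerically for small $d$.

## A. Computing the free energy

Here we prove Theorem 4. Let $F(n,D)=E\log\int\exp(\sum_{i\le n}U(Z_i\mathbf v))\,d\mathbf v$. By the Gaussian Poincaré inequality, the logarithm has variance $O(n)$. So it suffices to find the limit of $F(n,D)/n$.

Jensen's inequality gives two facts that we use repeatedly. Adding one block $Z_i$ changes an expected log-partition function by an amount between $EU(\mathbf g)$ and $\log Ee^{U(\mathbf g)}$. Also, $F(n,D)$ is nondecreasing in $D$, as one sees by averaging over great subspheres.

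### A.1. Tools

We quote two results from spin glass theory. Both are also restated in [10, Section 2].

**(R1) Ruelle cascades** [14, Chapter 2], [15]. Let $(w_\gamma)_{\gamma\in\mathbb N^r}$ be the cascade weights with parameters $0<m_1<\dots<m_r<1$. Attach i.i.d. marks to the non-root vertices of the tree. Let $X_r(\gamma)$ be a fixed function of the marks on the path to $\gamma$. Put $X_{l-1}=m_l^{-1}\log E_le^{m_lX_l}$, where $E_l$ integrates the mark at depth $l$, and assume $X_0$ is finite. Then $\log\sum_\gamma w_\gamma e^{X_r(\gamma)}$ has mean $X_0$, and its variance is bounded in terms of the $m_l$ alone. Two leaves sampled independently with weights proportional to $w_\gamma e^{X_r(\gamma)}$ agree to depth at least $l$ with overall probability $1-m_l$.

A measure $\zeta$ with atoms $q_0<\dots<q_r$ defines a cascade with $m_l=\zeta(q_{l-1})$. In it, two leaves that agree to depth exactly $l$ have overlap $q_l$.

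**(R2) Overlap arrays** [14, Chapter 2]. Let $(R_{ll'})$ be a limit in law of the arrays of inner products of i.i.d. samples from random probability measures on unit spheres. Suppose it satisfies the Ghirlanda–Guerra identities

$$j\,E[fR_{1,j+1}^p]=Ef\cdot ER_{12}^p+\sum_{l=2}^jE[fR_{1l}^p]\tag{8}$$

for all $j\ge2$, $p\ge1$ and bounded continuous functions $f$ of the first $j$ samples' overlaps. Then the law $\zeta$ of $R_{12}$ is supported on $[0,1]$. Moreover, the off-diagonal array is the limit in law of the cascade arrays of finitely supported measures converging to $\zeta$. This rests on Panchenko's ultrametricity theorem.

Write $Q_\zeta$ for the quantile function of $\zeta$. The next lemma is the vector form of the order property in [10].

**Lemma 7.** *For Lipschitz $U$, the functional $\Psi_U$ extends continuously to all probability measures on $[0,1]$. If $\zeta$ is finitely supported and $\int_m^1Q_{\zeta'}\ge\int_m^1Q_\zeta$ for all $m\in[0,1]$, then $\Psi_U(\zeta')\le\Psi_U(\zeta)$.*

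*Proof.* By mollification we may assume $U$ is smooth. Suppose the quantile function equals $q_l$ on $[m_l,m_{l+1})$, where $0=m_0<\dots<m_{r+1}=1$. Put $f_r=T_{1,1-q_r}U$ and $f_{l-1}=T_{m_l,q_l-q_{l-1}}f_l$, with $q_{-1}=0$. Then $\Psi_U=f_{-1}(0)$.

The function $h=T_{a,\tau}f$ solves $\partial_\tau h=\frac12(\Delta h+a\|\nabla h\|^2)$. Hence

$$\frac{\partial\Psi_U}{\partial q_l}=-\frac12(m_{l+1}-m_l)\,e_l,\qquad e_l=E\|\nabla f_l(z_l)\|^2,$$

where $(z_l)$ is the tilted chain. The sequence $\nabla f_l(z_l)$ is a martingale, so $0\le e_0\le\dots\le e_r\le\operatorname{Lip}(U)^2$. Thus $\Psi_U$ is Lipschitz for the $L^1$ distance between quantile functions, which gives the extension.

Interpolate linearly from $Q_\zeta$ to $Q_{\zeta'}$, both being step functions on a common grid. With $e_{-1}=0$, summation by parts shows that the derivative of $\Psi_U$ is

$$-\frac12\sum_l(e_l-e_{l-1})\int_{m_l}^1(Q_{\zeta'}-Q_\zeta)\le0.$$

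For general $\zeta'$, replace $Q_{\zeta'}$ by its averages on fine grids containing the jumps of $Q_\zeta$. This preserves the tail integrals at the grid points. ∎

Rounding a measure down to a fine grid in $[0,1)$ and moving a small mass to $0$ does not increase $S$, and changes $\Psi_U$ arbitrarily little. So the infimum defining $\mathcal F(U)$ is unchanged if we allow all measures on $[0,1]$. It is also unchanged if we require an atom at $0$.

We now introduce the usual perturbation. Let $s=n^{2/5}$ and $\delta=n^{-1/10}$. Let $g_p$, $p\le n$, be independent centered Gaussian fields with covariances $(\mathbf v\cdot\mathbf v')^p$. For an independent random finite measure $\pi$ on a unit sphere, and for $x\in[0,3]^n$, put

$$\varphi(x)=\log\int\exp\Big(s\sum_p2^{-p}x_pg_p(\mathbf v)\Big)d\pi(\mathbf v),\qquad\bar\varphi=E\varphi.$$

Let $\langle\cdot\rangle$ be the associated Gibbs average, and $R_{12}$ the inner product of two samples. The perturbation increases $\bar\varphi$ by $O(s^2)=o(n)$. Gaussian integration by parts gives

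$$\partial_{x_p}\bar\varphi=s^24^{-p}x_p\big(1-E\langle R_{12}^p\rangle\big)\in[0,\,2s^24^{-p}x_p].\tag{9}$$

Let $\mathsf D_p(x)=\bar\varphi(x+\delta\mathbf e_p)+\bar\varphi(x-\delta\mathbf e_p)-2\bar\varphi(x)$, which is nonnegative by convexity.

**Lemma 8.** *Suppose $\sup_x\operatorname{Var}\varphi(x)=O(n)$. Let $x=x(n)\in[1,2]^n$ satisfy $\mathsf D_p(x)=o(s^2\delta)$ for each fixed $p$. Then, along a subsequence, the law of $R_{12}$ tends to a measure $\zeta$ on $[0,1]$, and the following holds. If $Y$ is an independent standard Gaussian matrix with a fixed number $b$ of rows, then*

$$E\log\langle e^{V(Y\mathbf v)}\rangle\to\Psi_V(\zeta),\qquad E\log\langle e^{-\|Y\mathbf v\|^2/(2\epsilon)}\rangle\to-\frac b2\int_0^1\frac{dq}{\epsilon+\Lambda(q)}$$

*for every Lipschitz $V:\mathbb R^b\to\mathbb R$ and every $\epsilon>0$.*

*Proof.* Let $y=(\bar\varphi(x+\delta\mathbf e_p)-\bar\varphi(x-\delta\mathbf e_p))/(2\delta)$. By Jensen's inequality,

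$$\delta\,\big\langle|s2^{-p}g_p-y|\big\rangle\le\log2+\max_\pm\big[\varphi(x\pm\delta\mathbf e_p)-\varphi(x)\mp\delta y\big].$$

The mean of the right side is at most $\mathsf D_p/2+O(\sqrt n)=o(s^2\delta)$. Hence $E\langle fg_p(\mathbf v^1)\rangle-E\langle f\rangle E\langle g_p\rangle=o(s)$ for every bounded function $f$ of $j$ samples. Integrating by parts and dividing by $s2^{-p}x_p$ gives (8) for any subsequential limit of the overlap array. Fix such a subsequence.

First let $V$ be bounded and continuous. Each moment $E\langle e^{V(Y\mathbf v)}\rangle^j$ is the mean of a continuous function of finitely many overlaps. For a cascade array with diagonal entries $1$, the same expression is the $j$-th moment of $\sum_\gamma w_\gamma\exp(T_{1,1-q_r}V(z_\gamma))$. Here $z_\gamma$ is the Gaussian field whose covariance is the cascade overlap times the identity. By (R1), applied conditionally on the part of $z_\gamma$ common to all leaves, the expected logarithm of this sum is $\Psi_V$. Approximating the logarithm by polynomials and using (R2) proves the claim for bounded $V$.

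In both cases of the lemma, $Ee^{V(\mathbf g)}$ and $EV(\mathbf g)^2$ are finite. Let $V_K$ be $V$ truncated to $[-K,K]$. Then $E|\langle e^V\rangle-\langle e^{V_K}\rangle|\to0$ as $K\to\infty$. By Jensen's inequality, the logarithms of both averages are bounded in $L^2$. These bounds are uniform over all Gibbs measures and cascades, so the truncation can be removed. The explicit value in the quadratic case follows by iterating

$$T_{a,\tau}\Big(-\frac{\|z\|^2}{2c}\Big)=-\frac{\|z\|^2}{2(c+a\tau)}-\frac b2\int_0^\tau\frac{dq}{c+aq}.\qquad∎$$

### A.2. The lower bound

We follow the telescoping scheme of [16]. Let $F_x(n',D')$ be the perturbed free energy with $n'$ blocks in dimension $D'$, with $s$ and $\delta$ still determined by $n$. Let $\mathcal H$ be its Hamiltonian. The restriction of $\mathcal H$ to a great subsphere has the law of the lower-dimensional Hamiltonian.

**Lemma 9.** *Fix $b\ge1$ and $\epsilon>0$, and let $\langle\cdot\rangle$ be the Gibbs average of the system $(n',D')$. Then*

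$$F_x(n',D')-F_x(n',D'-b)\ge-E\log\langle e^{-\|Y\mathbf v\|^2/(2\epsilon)}\rangle-\frac b2\log\Big(1+\frac1\epsilon\Big)-o(1),$$

*where the error depends only on $b$ and $D'$ and vanishes as $D'\to\infty$.*

*Proof.* Let $\phi_\epsilon$ be the density of $\mathcal N(0,\epsilon I_b)$. Let $Y'=Y+\sqrt\epsilon\,Y''$, where $Y''$ is an independent copy of $Y$. For unit $\mathbf v$ we have $\phi_{\epsilon+\eta}(Y\mathbf v)=E_{Y''}\phi_\eta(Y'\mathbf v)$. Letting $\eta\downarrow0$ and applying Fatou's lemma gives

$$\int e^{\mathcal H}\phi_\epsilon(Y\mathbf v)\,d\mathbf v\ge E_{Y''}\Big[c_{D'}\det(Y'Y'^{T})^{-1/2}\int_{\ker Y'}e^{\mathcal H}d\mathbf v\Big].$$

The last integral is the average over the unit sphere of $\ker Y'$. The constant $c_{D'}\sim(D'/2\pi)^{b/2}$ is the density at $0$ of $b$ coordinates of a uniform unit vector. Take logarithms and expectations, and use Jensen's inequality together with $E\log\det(Y'Y'^T)\le b\log((1+\epsilon)D')$. ∎

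Fix positive integers $a,b$ with $b/a<\kappa$. Let $J=\lfloor n/a\rfloor$. For $\sqrt J\le j<J$ put

$$\Delta_j(x)=\big[F_x(aj+a,bj+b)-F_x(aj,bj+b)\big]+\big[F_x(aj,bj+b)-F_x(aj,bj)\big].$$

These increments are bounded below by $aEU(\mathbf g)$, and their sum is at most $F(n,D)+o(n)$.

Let $\mathsf D_p$ refer to the system $(aj,bj+b)$. By (9), its average over $x\in[1,2]^n$ is at most $6s^24^{-p}\delta^2$. Averaging over $j$ and $x$, we can therefore choose them so that

$$\Delta_j(x)+s^{-2}\delta^{-3/2}\sum_p\mathsf D_p(x)\le aF(n,D)/n+o(1).$$

In particular $\mathsf D_p(x)=O(s^2\delta^{3/2})$. So Lemma 8 applies along a subsequence on which $F(n,D)/n$ tends to its lower limit.

Take $V(z_1,\dots,z_a)=\sum_iU(z_i)$ in Lemma 8. This shows that the first bracket in $\Delta_j$ tends to $a\Psi_U(\zeta)$. By Lemmas 8 and 9, the second bracket has lower limit at least $bS_\epsilon(\zeta)$ for every $\epsilon>0$. Letting $\epsilon\downarrow0$,

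$$\liminf\frac{F(n,D)}n\ge\inf_\zeta\Big\{\Psi_U(\zeta)+\frac baS(\zeta)\Big\}.$$

The right side is a finite concave function of $b/a>0$, hence continuous. Letting $b/a\uparrow\kappa$ proves the lower bound.

### A.3. The upper bound

This is the contact-point argument of [10, 12]. Fix $\zeta$ with atoms $0=q_0<\dots<q_r<1$. If $r=0$, the bound is Jensen's inequality, so assume $r\ge1$. Put $m_l=\zeta(q_{l-1})$, $m_{r+1}=1$, $\Lambda_l=\Lambda(q_l)$, and

$$a_l=1-\int_{m_l}^1Q_\zeta=\Lambda_l+m_lq_l=\Lambda_{l-1}+m_lq_{l-1}.\tag{10}$$

Direct integration gives $2S(\zeta)=\sum_{l=1}^rm_l^{-1}\log(\Lambda_{l-1}/\Lambda_l)+\log\Lambda_r$.

Attach independent standard Gaussian vectors in $\mathbb R^D$ to the vertices of the cascade. For $h\in[0,\infty)^r$, let $\mathbf y_\gamma$ be their sum along the path to $\gamma$, with weight $\sqrt{h_l}$ at depth $l$. Let $\Pi$ be Poisson with mean $t\in[0,n]$. Define $\varphi(t,h,x)$ as in Section A.1, with

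$$d\pi(\mathbf v)=\sum_\gamma w_\gamma\exp\Big(\sum_{i\le\Pi}U(Z_i\mathbf v)+\sqrt D\,\mathbf y_\gamma\cdot\mathbf v\Big)d\mathbf v.$$

The variance of $\varphi$ is $O(n)$. Indeed, given $\Pi$, the $Z_i$ and the $g_p$, its variance is bounded by (R1). Its conditional mean is Lipschitz in these Gaussian variables, with squared constant $O(\Pi+s^2)$. Its mean given $\Pi$ alone is Lipschitz in $\Pi$.

Fix $\epsilon>0$ and set

$$\Omega(t,h,x)=\bar\varphi(t,h,x)-t(\Psi_U(\zeta)+\epsilon)-\frac D2\sum_la_lh_l-2s^2\sum_p4^{-p}(x_p-1)^2.$$

**The value at $t=0$.** Let $I(b)=b-1-\log b$. For $b\ge1$ and $\boldsymbol\xi\sim\mathcal N(0,I_D/b)$, Stirling's formula gives $P(\|\boldsymbol\xi\|^2\ge D)\ge e^{-DI(b)/2}/(Cb\sqrt D)$. Also $Ee^{\mathbf y\cdot\boldsymbol\xi}=e^{\|\mathbf y\|^2/(2b)}$, and spherical averages of $e^{\mathbf y\cdot\boldsymbol\xi}$ increase with the radius. Hence

$$\log\int e^{\sqrt D\,\mathbf y\cdot\mathbf v}d\mathbf v\le\frac{\|\mathbf y\|^2}{2b}+\frac D2I(b)+\log(Cb\sqrt D).$$

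Put $b_0=1/\Lambda_0\ge1$ and $b_l=b_{l-1}+m_lh_l$, and use this bound with $b=b_r$. The recursion in (R1), started from $\|\mathbf y_\gamma\|^2/(2b_r)$, ends at $\frac D2\sum_lm_l^{-1}\log(b_l/b_{l-1})$. Summation by parts, using (10), gives

$$I(b_r)+\sum_{l=1}^r\frac1{m_l}\log\frac{b_l}{b_{l-1}}-\sum_{l=1}^ra_lh_l=2S(\zeta)-\sum_{l=1}^r\Big(\frac1{m_l}-\frac1{m_{l+1}}\Big)I(b_l\Lambda_l).$$

Since $I\ge0$ and $\log b_r\le I(b_r\Lambda_r)+O(1)$, we obtain, uniformly in $h$ and $x$,

$$\Omega(0,h,x)\le DS(\zeta)-\frac D4\Big(\frac1{m_r}-1\Big)I(b_r\Lambda_r)+o(n).\tag{11}$$

The derivative $\partial_t\Omega$ is bounded. So by (11), $\Omega$ attains its maximum over $[0,n]\times[0,\infty)^r\times[0,3]^n$.

**The maximum is attained at $t=0$.** Suppose instead that a maximizer has $t>0$ for infinitely many $n$. By (9), the maximizer has $x\in[1,2]^n$. Maximality then gives $\mathsf D_p\le4s^24^{-p}\delta^2$. So Lemma 8 applies, with some limiting overlap law $\zeta'$.

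The derivative $\partial_t\bar\varphi$ equals $E\log\langle e^{U(Y\mathbf v)}\rangle$, where $Y$ is a new block. Since $\partial_t\Omega\ge0$ at the maximizer,

$$\Psi_U(\zeta')\ge\Psi_U(\zeta)+\epsilon.\tag{12}$$

Let $\mathcal E_l$ be the event that the leaves of two samples agree to depth at least $l$. By (R1), it has probability $1-m_l$. Integration by parts gives $\partial_{h_l}\bar\varphi=\frac D2(1-E\langle R_{12}1_{\mathcal E_l}\rangle)$. Since the right derivative of $\Omega$ in $h_l$ is nonpositive,

$$E\langle R_{12}1_{\mathcal E_l}\rangle\ge\int_{m_l}^1Q_\zeta.$$

The integral of a random variable over an event of probability $1-m$ is at most the integral of its quantile function over $[m,1]$. Hence $\int_m^1Q_{\zeta'}\ge\int_m^1Q_\zeta$ at $m=m_1,\dots,m_{r+1}$. The inequality also holds at $m=0$, since $Q_\zeta$ vanishes on $[0,m_1)$ and $Q_{\zeta'}\ge0$. Between these points the left side is concave and the right side is linear, so it holds for all $m$. Lemma 7 now contradicts (12).

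For large $n$ we therefore have $\Omega(n,0,\mathbf 1)\le DS(\zeta)+o(n)$ by (11). Removing the perturbation and the Poisson randomization costs $o(n)$. Thus $\limsup F(n,D)/n\le\Psi_U(\zeta)+\epsilon+\kappa S(\zeta)$, which completes the proof of Theorem 4. ∎

## B. Computing the lower bound on $\mathcal P_*$ for large $d$

Fix $0<C<C_*$, and choose $\eta\in(0,\frac12)$ with $(1-2\eta)^3C_*>C$. Put $\delta=Cd^{-2/3}$ and define $p$ by $1-2p=\rho+\delta$. We suppose that $\mathcal P_*<1-2p$ for infinitely many $d$, and derive a contradiction. All limits below are along these $d$.

By (4), there are $\theta,c,\mu$ with $\mathcal P_\theta(1/d,c,\mu)<\theta(1-2p)$. Rescale time to $[0,1]$, and put $\lambda(q)=c+\frac1d\int_q^1\mu$. This function is positive, nonincreasing and concave. The assumption becomes

$$f(0,0)+\frac{\rho^2}2\int_0^1\frac{dq}\lambda<\theta(1-2p),\tag{13}$$

where $f(q,z)$ is obtained from $f(1,\cdot)=u_\theta^c$ by the operators $T$. Between the jumps of $\mu$ it solves

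$$\mathcal Lf:=\partial_qf+\frac1{2d}\big(\Delta f+\mu\|\nabla f\|^2\big)=0.$$

We use the standard control inequality for this equation (see [17]). Let $B$ be a Brownian motion in $\mathbb R^d$, let $a$ be adapted and square integrable, and let $z_q=\frac1d\int_0^q\mu a+B_q/\sqrt d$. Itô's formula and completion of the square give

$$f(0,0)\ge E\Big[f(q,z_q)-\frac1{2d}\int_0^q\mu\|a\|^2\Big].\tag{14}$$

### B.1. The two branches

Let $f^+$ be the solution with terminal value $\|z\|+c/2-\theta$. For $b'>0$ let

$$f^-(q,z)=\theta-\frac{b'}2-\frac{\|z\|^2}{2(b'+\lambda(q))}-\frac12\int_q^1\frac{1}{b'+\lambda}.$$

Then $\mathcal Lf^-=0$. Both $\|y\|-\theta$ and $\theta-b'/2-\|y\|^2/(2b')$ are at most $u_\theta(y)$. So $f\ge\max(f^+,f^-)$ at time $1$, and hence at all times. Define

$$\Gamma=f(0,0)-pf^+(0,0)-(1-p)f^-(0,0)\ge0,$$

$$J=pf^+(0,0)+(1-p)f^-(0,0)+\frac{\rho^2}2\int_0^1\frac{dq}\lambda-\theta(1-2p).$$

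Then (13) says that $J+\Gamma<0$. In particular $J<0$ for every $b'$.

Choose $b>\lambda(0)$ with $\int_0^1(b-\lambda)^{-2}=1$. Such a $b$ exists because $\lambda$ is Lipschitz, and it satisfies $b\ge1$. Apply (14) to $f^+$ with $a_q=d^{-1/2}\int_0^q(b-\lambda)^{-1}dB$. Then $a_1\sim\mathcal N(0,I/d)$ and $z_1+ca_1=ba_1$. Also $f^+(1,z_1)\ge\|z_1+ca_1\|-c\|a_1\|^2/2-\theta$, and $E\|a_1\|\ge1-1/d$. Therefore

$$f^+(0,0)+\theta\ge b-\frac bd-\frac12\int_0^1\frac{\lambda\,dq}{(b-\lambda)^2}=\frac b2-\frac bd+\frac12\int_0^1\frac{dq}{b-\lambda}.$$

Taking $b'=1$ gives $0>J\ge p(b/2-b/d)-1$, so $b$ is bounded.

From now on take $b'=pb/(1-p)$. Put $w=pb+(1-p)\lambda$ and $\bar\lambda=\rho b/(1+\rho)$. Then

$$\begin{aligned}2J+\frac{2pb}d&\ge\int_0^1\Big(\frac p{b-\lambda}+\frac{\rho^2}\lambda-\frac{(1-p)^2}w\Big)dq\\&=\int_0^1\Big(\frac{p(1+\rho)^2(\lambda-\bar\lambda)^2}{(b-\lambda)\lambda w}-\frac{(1+\rho)\delta}w\Big)dq.\end{aligned}\tag{15}$$

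Since $J<0$, $0<\lambda<b$ and $p\le w\le b$, it follows that $\int_0^1(\lambda-\bar\lambda)^2=O(\delta)$.

By monotonicity, $\lambda-\bar\lambda\to0$ uniformly on compact subsets of $(0,1)$. Concavity gives $\lambda(q)\ge(1-q)\lambda(0)$, so also $\lambda(0)-\bar\lambda\to0$. The equation defining $b$ now forces $b-\bar\lambda\to1$. Thus

$$b\to1+\rho,\qquad\bar\lambda\to\rho,\qquad b'\to1-\rho,\qquad\int_0^1\frac{dq}w\to\frac2{1+\rho}.$$

On $[\eta,1-\eta]$, the coefficient of $(\lambda-\bar\lambda)^2$ in (15) tends uniformly to $\alpha/\rho$. Put $x=\mu(\eta)/d$. On this interval $\lambda$ has slope at most $-x$, so $\int_\eta^{1-\eta}(\lambda-\bar\lambda)^2\ge x^2(1-2\eta)^3/12$. We conclude that

$$J\ge(1-o(1))(1-2\eta)^3\frac{\alpha x^2}{24\rho}-(1+o(1))\delta.\tag{16}$$

In particular, $\mu(\eta)=O(d^{2/3})$.

### B.2. The gain from choosing a branch

Let $\bar\mu=\max(\mu(\eta),d^{3/5})$, so that $\sqrt d\ll\bar\mu\ll d$. We claim that

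$$\Gamma\ge\frac{H-o(1)}{\bar\mu}.\tag{17}$$

Let $\Phi$ be the standard normal distribution function, and define

$$\psi(s,y)=\frac1{\bar\mu}\log\Big[e^{\bar\mu y}\,\Phi\Big(\frac{\bar\mu s}2+\frac ys\Big)+\Phi\Big(\frac{\bar\mu s}2-\frac ys\Big)\Big].$$

Then $\psi(0^+,y)=y_+$. If $H_p$ is the binary entropy of $p$, then $H_p\to H$ and

$$\psi(\infty,y)=\bar\mu^{-1}\log(1+e^{\bar\mu y})\ge py+H_p/\bar\mu.$$

Differentiation gives $0\le\psi_y\le1$ and

$$\psi_s=s\big(\psi_{yy}-\bar\mu\,\psi_y(1-\psi_y)\big)=e^{-\bar\mu\psi}\,\Phi'\Big(\frac{\bar\mu s}2-\frac ys\Big).$$

In particular $\psi\ge y_+\ge y/2$, and therefore $0\le\psi_s\le\Phi'(\bar\mu s/2)$.

Let $X=f^+-f^-$. The function $f^+$ is convex and even in $z$, so $z\cdot\nabla f^+\ge0$. Hence, for large $d$,

$$\|\nabla X\|\ge\frac{\|z\|}{b'+\lambda}\ge\frac{\|z\|}2.$$

On $[0,\eta]$ define

$$s(q)=\sqrt{\frac{\eta^2-q^2}{16d}},\qquad\tilde f=f^-+\psi(s(q),X).$$

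At time $\eta$ we have $\tilde f=\max(f^+,f^-)\le f$. For $q<\eta$, the identities $\mathcal Lf^\pm=0$ and the bound $\mu\le\bar\mu$ give

$$\begin{aligned}\mathcal L\tilde f&=s'\psi_s+\frac{\|\nabla X\|^2}{2d}\big(\psi_{yy}-\mu\psi_y(1-\psi_y)\big)\\&\ge\frac{\psi_s}{2ds}\Big(\|\nabla X\|^2-\frac q8\Big)\ \ge\ -|s'|\,\Phi'(\bar\mu s/2)\,1_{\{\|z\|^2<q/2\}}.\end{aligned}$$

Use the control $a_q=\nabla\tilde f(q,z_q)$ in (14). It is locally Lipschitz in $z$ for $q<\eta$, and it is bounded by a constant times $1+\|z\|$, uniformly in $d$. Applying Itô's formula to $\tilde f$, we obtain

$$f(0,0)\ge\tilde f(0,0)-\int_0^\eta|s'|\,\Phi'(\bar\mu s/2)\,P(\|z_q\|^2<q/2)\,dq.$$

Since $\bar\mu/d\to0$, Gronwall's inequality gives $\sup_{q\le\eta}\|z_q-B_q/\sqrt d\|\to0$ in probability. So $P(\|z_q\|^2<q/2)\to0$ uniformly on $[\eta/2,\eta]$. Combining this with the bounds on $\psi(\infty,y)$ and $\psi_s$,

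$$\Gamma\ge\frac{H_p}{\bar\mu}-\int_{s(\eta/2)}^\infty\Phi'(\bar\mu s/2)\,ds-o(1)\int_0^\infty\Phi'(\bar\mu s/2)\,ds.$$

The last integral equals $1/\bar\mu$. The other is $o(1/\bar\mu)$, because $\bar\mu\,s(\eta/2)\to\infty$. This proves (17).

We can now finish. If $\mu(\eta)\le d^{3/5}$, then (16) and (17) give

$$J+\Gamma\ge(H-o(1))d^{-3/5}-O(d^{-2/3})>0.$$

Otherwise $\bar\mu=dx$, and (7), (16) and (17) give

$$J+\Gamma\ge\big((1-2\eta)^3C_*-C-o(1)\big)d^{-2/3}>0.$$

In both cases this contradicts (13) for large $d$. Hence $\mathcal P_*\ge\rho+(C_*-o(1))d^{-2/3}$, which completes the proof of Theorem 2(c). ∎
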